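\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corx}{Corollary}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ev}{ev}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Rq}{\RR_{\mathcal Q}}
\newcommand{\Rd}{\RR_{\mathcal D}}
\newcommand{\dbar}{\bar\partial}

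\begin{document}

\title[Transition maps are o-minimal]{Transition maps of planar analytic vector fields are o-minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37C27, 34C07, 03C64}
\keywords{Transition maps, saddle-nodes, quasianalyticity, o-minimal structures}

\begin{abstract}
We prove that a single o-minimal expansion of the real field defines the transition maps of all planar analytic vector fields at all their isolated singularities. This answers a question of Kaiser, Rolin and Speissegger, who treated non-resonant hyperbolic saddles. The same structure defines the transition maps of every analytic unfolding of a hyperbolic saddle, as functions of the point and the parameter, and all of Ilyashenko's almost regular germs.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be an isolated singularity of a real analytic vector field $\xi$ in the plane. Suppose that a trajectory entering $p$ and a trajectory leaving $p$ bound a hyperbolic sector. Choose an analytic transversal to each of them, with a coordinate that vanishes on the trajectory and is positive in the sector. The flow carries the first transversal to the second, and the resulting germ at $0^+$ is a \textbf{transition map}. Return maps of polycycles are compositions of such germs. This led Kaiser, Rolin and Speissegger \cite{KRS} to the following

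\medskip
\noindent\textbf{Question:} is there one o-minimal expansion of the real field that defines all transition maps?
\medskip

They answered it for hyperbolic saddles with an irrational ratio of eigenvalues, by constructing an o-minimal structure $\Rq$. That structure also accommodates unfoldings in which the linear part stays fixed. Speissegger \cite{Spe} and Galal, Kaiser and Speissegger \cite{GKS} later built Hardy fields containing the transition maps of all hyperbolic saddles. These are results in one variable, motivated by the conjecture, recorded in \cite{GKS}, that Ilyashenko's almost regular germs generate an o-minimal structure.

We answer the Question without restriction on the singularity, and we prove that conjecture.

\begin{thmA}
There is an o-minimal expansion $\Rd$ of the real field that defines:
\begin{enumerate}
\item every transition map of every planar analytic vector field at an isolated singularity;
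\item for every analytic family $\xi_\mu$ such that $\xi_0$ has a hyperbolic saddle, the transition map $g_\mu(t)$ at that saddle, as a function of $(t,\mu)$ near $0$;
\item the exponential function, all almost regular germs, and all sets definable in $\Rq$.
\end{enumerate}
\end{thmA}

In (2) the saddle may be resonant, and its eigenvalues may vary with $\mu$. The structure $\Rd$ is generated by the \emph{basic functions} listed in Section \ref{transition}. By theorems of Lion \cite{Lion} and Wilkie \cite{Wil99}, its o-minimality follows from

\begin{thmB}
A system of $n$ equations in $n$ real unknowns, each polynomial in the unknowns and in partial derivatives of basic functions of the unknowns, has finitely many regular solutions.
\end{thmB}

\begin{corx}
Let $P_0$ be the return map of a polycycle of an analytic vector field $\xi_0$.
\begin{enumerate}
\item The germ $P_0$ is definable in $\Rd$. Hence it is the identity or has no small positive fixed points.
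\item If all vertices are hyperbolic, then for every analytic unfolding $\xi_\mu$ the return map $P_\mu(t)$ is definable near $(t,\mu)=0$. Hence the number of its isolated fixed points is bounded, and the small parameters fall into finitely many definable sets, over each of which the set of fixed points is topologically trivial.
\end{enumerate}
\end{corx}

What is new here is the definability. The finiteness in (1) is the theorem of \'Ecalle \cite{Eca} and Ilyashenko \cite{Ily}; see Yeung \cite{Yeu} for a difficulty in the latter proof. The bound in (2) is the subject of Mourtada's preprint \cite{Mou}. A recent preprint of OpenAI \cite{OAI} claims a uniform bound on the number of limit cycles in each degree. Its main theorem is a counting statement, but it passes through a finiteness theorem akin to Theorem B, which may offer another route to Theorem A. We use none of these results.

The proof of Theorem B runs as follows. An infinite set of regular solutions yields a nonstandard one, whose large coordinates fall into finitely many scales $X_1\ll\dots\ll X_k$. By induction on $j$, we show that a function which involves only the first $j$ scales, and is smaller than every power of $e^{-X_j}$ at the point, vanishes on a nearby manifold of positive dimension (Theorem \ref{main}). Formal Weierstrass division shows that this smallness persists when the point is moved. Curve selection then moves the point to a curve, along which a Phragm\'en--Lindel\"of argument applies.

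Several ideas are borrowed. Counting independent valuations comes from Wilkie \cite{Wil96}. The use of the Phragm\'en--Lindel\"of principle, also for functions with Stokes phenomenon, is Ilyashenko's \cite{Ily}. Proposition \ref{qa} is a relative Watson lemma in the spirit of \cite{MaR}, and Lemma \ref{geometry} is related to \cite{KS}. Ordered scales along a sequence of solutions, smoothly glued sectorial determinations and weighted Cauchy transforms all appear in \cite{OAI}. Where that paper develops a calculus of implicit functions, we use Noetherian rings and curve selection.

We leave two questions open.
\begin{enumerate}
\item Does Theorem A(2) extend to unfoldings of saddle-nodes, or of arbitrary singularities?
\item Is $\Rd$ model complete in a natural language, and does it admit analytic cell decomposition? Both hold for $\Rq$.
\end{enumerate}

Section \ref{scales} introduces our rings of functions, and Section \ref{transition} shows that they contain the transition maps. Sections \ref{weier} and \ref{shadows} contain the algebra and the curve selection, and Section \ref{PL} the complex analysis in one variable. The induction is completed in Section \ref{curves}. Theorems A and B are proved in Section \ref{omin} and the Corollary in Section \ref{poly}.

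\section{Scales and asymptotic expansions}\label{scales}

Fix $1\le k\le N$ and coordinates $z=(z_1,\dots,z_N)$. Put $X_0:=1$ and $X_i:=(z_1\cdots z_i)^{-1}$ for $1\le i\le k$. For $0\le j\le k$, let $D_j(C)$ be the set of $z\in\CC^N$ with $\|z\|<1/C$, $z_1\cdots z_j\ne0$ and
\[
\re X_i>C\bigl(\re X_{i-1}+|X_i|^{1/2}\bigr)\qquad(1\le i\le j).
\]
``On $D_j$'' means on $D_j(C)$ for some $C$. A subset of $\RR$ is \textbf{natural} if it has finitely many elements below every bound. We write $f^\dagger(z):=\overline{f(\bar z)}$.

\begin{df}
Put $\cH_0:=\CC\{z\}$. For $j\ge1$, let $\cH_j$ be the ring of germs of holomorphic functions on $D_j$ that can, for every $n$, be approximated on $D_j$ within $O(e^{-n\re X_j})$ by a finite sum $\sum f_\nu e^{-\nu X_j}$ with $\nu\in\RR$ and $f_\nu\in\cH_{j-1}[X_j]$.
\end{df}

The $f_\nu$ are $O(e^{\epsilon\re X_j})$ on $D_j$ for every $\epsilon>0$. They are meromorphic in $z_j$ at $0$, hence unique, and the exponents $\nu$ form a natural set. Cauchy's estimates on polydiscs of radius $|X_j|^{-3}$ show that $\cH_j$ is closed under partial derivatives, and that expansions can be differentiated termwise. It is also closed under $\dagger$.

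A \textbf{form} is a function $L=c_1X_1+\dots+c_kX_k+\ell(z_{k+1},\dots,z_N)$ with $c_i\in\RR$ and $\ell$ real affine. Its \textbf{level} $\lev L$ is the largest $i$ with $c_i\ne0$, or $0$ if there is none. The form is \textbf{positive} if that $c_i$ is positive. We have $L,e^L\in\cH_{\lev L}$, and $1/L\in\cH_0$ if $\lev L\ge1$.

\subsection*{Stokes functions}

\begin{df}\label{stokes}
A \textbf{Stokes function} is the member $\phi=\phi_0$ of a family $(\phi_l)_{l\in\mathbb Z}$, where $\phi_l$ is holomorphic for $\re T$ large and $|\im T-(l+\frac12)\pi|<\frac78\pi$, such that, uniformly in $l$:
\begin{enumerate}
\item[(S1)] the $\phi_l$ have a common asymptotic expansion in $\CC[[e^{-T/p}]]$, for some positive integer $p$;
\item[(S2)] $\phi_l-\phi_{l-1}=O(\exp(-c|e^T|))$ for $|\im T-l\pi|\le\pi/3$, with $c>0$;
\item[(S3)] $\phi_{-1}=\phi^\dagger=\phi\cdot F(\phi\,e^{\beta T-e^T})$ for real $T$, where $\beta\in\RR$ and $F$ is a holomorphic germ with $F(0)=1$.
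\end{enumerate}
\end{df}

We use two extensions of $\phi$, and likewise of each derivative of $\phi$. The \textbf{glued determination} is defined for all $T$ with $\re T$ large. It is made by a partition of unity in $\im T$ that passes from $\phi_{l-1}$ to $\phi_l$ on $-\pi/4\le\im T-l\pi\le-\pi/8$. Locally it differs from some $\phi_l$ by $O(\exp(-c|e^T|))$, together with its derivatives.

Applying $\dagger$ to (S3) expresses $\phi$ in terms of $\phi_{-1}$. This continues $\phi$ holomorphically, for $\re T$ large, to
\[
\Sigma:=\{-\tfrac\pi8\le\im T\le\tfrac{3\pi}4\}\cup\{|\im T|<\tfrac\pi2,\ \re e^T\ge|e^T|^{1/2}\}.
\]
We call the result the \textbf{exact determination}. The two determinations agree on the first part of $\Sigma$ and differ by $O(\exp(-\frac13\re e^T))$ on the second.

\subsection*{The rings $R_j$}

Fix finitely many Stokes functions $\phi_\iota$, with constants $\beta_\iota$. Fix also positive forms $T_\iota,Z_\iota$ with $1\le\lev T_\iota<\lev Z_\iota$, all with independent differentials. Put $E_\iota:=e^{\beta_\iota T_\iota-Z_\iota}$ and $I_j:=\{\iota:\lev T_\iota\le j\}$. We call $Z_\iota=e^{T_\iota}$ the \textbf{structure equations}.

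Let $R_j$ be the $\cH_j$-algebra generated by
\[
\phi_\iota^{(n)}(T_\iota)\quad(\iota\in I_j),\qquad F\bigl(\phi_\iota(T_\iota)E_\iota\bigr)\quad(\lev Z_\iota\le j,\ F\in\CC\{t\}).
\]
Its elements are holomorphic germs on the sets
\[
D_j^\circ(C):=\{z\in D_j(C):|\im T_\iota|<\pi/8\text{ for }\iota\in I_j\}.
\]
The ring $R_j$ is closed under partial derivatives. For $j\ge1$, each $f\in R_j$ has a termwise differentiable expansion with natural support,
\begin{equation}\label{expansion}
f\sim\sum_\nu f_\nu e^{-\nu X_j},\qquad f_\nu\in R_{j-1}[X_j].
\end{equation}
Indeed this holds for the generators, by (S1) and by Taylor expansion of $F$. An expression for $f$ in the generators and a choice of determinations extend $f$ smoothly to $D_j$, as long as $T_\iota\in\Sigma$ for the exact ones. The expansion \eqref{expansion} stays valid there.

The ring $R_j$ need not be closed under $\dagger$. Differentiating (S3) gives a substitute:

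\begin{lemma}\label{conj}
Where $Z_\iota=e^{T_\iota}$, the difference $\phi_\iota^{(n)}(T_\iota)^\dagger-\phi_\iota^{(n)}(T_\iota)$ is $E_\iota$ times a polynomial in $e^{T_\iota}$, $E_\iota$, the $\phi_\iota^{(m)}(T_\iota)$ and functions $F(\phi_\iota(T_\iota)E_\iota)$. On the same set, $\dagger$ maps functions of the last kind to functions of that kind. \qed
\end{lemma}

\subsection*{Nonstandard points}

We work in an ultrapower ${}^*\RR$ and use one symbol for a standard object and its extension. Constants such as $c,C,n,\epsilon$ are standard. Neighbourhoods, connectedness and compactness of nonstandard sets are meant internally.

A point $a\in{}^*\RR^N$ is \textbf{$j$-admissible} if it is infinitesimal, $a_1,\dots,a_k>0$, and the structure equations hold at $a$ for $\iota\in I_j$. It then lies in every $D_k^\circ(C)$.

For $j\ge1$, a number $y\in{}^*\CC$ is \textbf{$j$-small} if $|y|\le e^{-cX_j(a)}$ for some $c>0$, and \textbf{$j$-flat} if this holds for all $c>0$. By convention, \textbf{$0$-flat} means $1$-small. Put
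\[
\ff_j:=\{f\in R_j:f(a)\text{ is $j$-flat}\},\qquad\fs_j:=\{f\in R_{j-1}:f(a)\text{ is $j$-small}\}.
\]
These are prime ideals, and $\fs_{j+1}\subseteq\ff_j$.

By \textbf{Newton's lemma} we mean the following form of the contraction principle. Let $\Lambda\ge2$, and let $G$ be a square system whose second derivative has norm at most $\Lambda$ within distance $1/\Lambda$ of a point $q$. Suppose $\|dG(q)^{-1}\|\le\Lambda$ and $\|G(q)\|\le\Lambda^{-5}$. Then $G$ has exactly one zero within $\Lambda^{-3}$ of $q$. This zero lies within $2\Lambda\|G(q)\|$ of $q$ and depends smoothly on parameters.

\section{Transition maps at elementary singularities}\label{transition}

\subsection*{Hyperbolic saddles}

Consider an analytic family of hyperbolic saddles. Straighten the separatrices, divide by a unit, linearize along both axes and rescale. All of this is analytic in $\mu$ and gives
\[
\dot x=x,\qquad\dot y=-y\bigl(\lambda(\mu)+\Phi(x,y,\mu)\bigr),
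\]
where $\lambda>0$ and $\Phi$ is divisible by $xy$ and holomorphic for $|x|,|y|<3$. For complex $T,S$, put $V(T,S,\mu):=v(1)$, where
\[
\frac{dv}{d\tau}=T\,\Phi\bigl(e^{-T(1-\tau)},e^{-S\tau-v},\mu\bigr),\qquad v(0)=0.
\]
Let $m:=\min(\re T,\re S)$. Wherever $|T|e^{-m}$ is small and $m>0$, the function $V$ is holomorphic and $V=O(|T|e^{-m})$. For $S=\lambda(\mu)T$, the transition map from $\{y=1\}$ to $\{x=1\}$ is $e^{-T}\mapsto e^{-S-V}$.

\subsection*{Saddle-nodes}

A real saddle-node with a hyperbolic sector in $x>0$ has the orbital form $x^{p+1}y'=-(p+bx^p)y+x^{p+1}r(x,y)$. We use the sectorial normalization theorem \cite{HKM,MR}. There is a unique series $\hat H=y+\sum_{n\ge1}H^{(n)}(y)x^n$, with coefficients holomorphic on a common disc, such that $\hat Hx^be^{-1/x^p}$ is a formal first integral. It is $p$-summable in every direction in which $x^p\notin\RR$. Writing $x=e^{-T/p}$, its sums $H_l$ therefore satisfy (S1) and (S2), uniformly in $y$, and $H_{-1}=H_0^\dagger$. Each $H_lx^be^{-1/x^p}$ is a first integral.

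For $x>0$, the curve $H_0=0$ is the only solution that stays small as $x\to0$, so it is real. On a transversal $\{x=x_1\}$ to this curve, the first integral given by $H_0$ has a holomorphic inverse $G$ near $0$. Put $\phi_l(T):=H_l(e^{-T/p},y_0)$ with $y_0\ne0$, $\beta:=-b/p$ and $Z:=e^T$. The transition map from $\{y=y_0\}$ to $\{x=x_1\}$ is then
\begin{equation}\label{sn}
D(Z)=G\bigl(\phi(T)e^{\beta T-Z}\bigr).
\end{equation}
Since $D$ is real, $\phi^\dagger e^{\beta T-Z}=((G^\dagger)^{-1}\circ G)(\phi e^{\beta T-Z})$. As $\phi$ and $\phi^\dagger$ both tend to $y_0$, this gives (S3). So $\phi$ is a Stokes function.

\subsection*{Basic functions}

The \textbf{basic functions} are $\exp$ and the following functions. Each is real analytic near a box $[R,\infty)^n\times K$, where $K$ is a compact box.
\begin{enumerate}
\item[(B1)] Restricted analytic functions ($n=0$).
\item[(B2)] Almost regular functions. These are the $f(T)$ that extend holomorphically to $\{\re T>C|T|^{1/2}\}$ and have there an asymptotic expansion $\sum P_l(T)e^{-\nu_lT}$, with polynomials $P_l$ and $\nu_l\to+\infty$. The corresponding almost regular germ is $f(-\log x)$.
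\item[(B3)] $f(e^{-T_1},\dots,e^{-T_n})$, for $f$ one of the generators of $\Rq$ on $[0,1]^n$.
\item[(B4)] $V(T,\lambda T,\mu)$, with $\lambda$ in a compact subinterval of $(0,\infty)$.
\item[(B5)] $D(Z)$ as in \eqref{sn}.
\end{enumerate}
Let $\Rd$ be the expansion of the real field by all basic functions, restricted to their boxes.

\begin{prop}\label{member}
Let $a$ be $k$-admissible. Substitute for the arguments of a basic function independent forms whose values at $a$ lie in its domain. In (B4), take $T$, $S=\lambda T$ and $\mu$ as the arguments. In (B5), if $Z(a)$ is infinite, assume that $Z=Z_\iota$ and $\phi=\phi_\iota$. Then the function and all its derivatives belong to $R_k$; in that last case they agree with elements of $R_k$ where $Z_\iota=e^{T_\iota}$.
\end{prop}

\begin{proof}
If all arguments have level $0$, we get an element of $\cH_0$. The cases $\exp$, (B2) and (B5) follow from the definitions. In the other two cases it suffices to place the function itself in $\cH_k$.

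For (B3) we use \cite[Proposition 5.6 and Corollary 5.7]{KRS}. They show that $f$ is holomorphic in the $e^{-T_i}$ of level $0$. They also write $f$, on a quadratic domain, as a finite sum of monomials in the $e^{-T_i}$ of highest level, with an error $O(\sum|e^{-nT_i}|)$ in these variables. The coefficients belong to the same class in the remaining variables. Induction on the level gives the claim.

In (B4), $T$ and $S$ are positive forms of the same level $j$, and $\lambda=S/T\in\cH_0$ has a value $\lambda_0>0$ at $0$. For each $n$ there is a function $\Psi(x,y,\lambda,\mu)$, divisible by $xy$ and holomorphic apart from a pole along $\lambda=\lambda_0$, with
\[
\bigl(x\partial_x-y(\lambda+\Phi)\partial_y\bigr)\Psi\equiv\Phi\pmod{(xy)^n}.
\]
To pass from $n$ to $n+1$, remove the monomials $x^ly^n$ and $x^ny^l$ of the error by dividing them by $l-\lambda n$ and $n-\lambda l$. Near $\lambda_0$, these divisors are either bounded away from $0$ or constant multiples of $\lambda-\lambda_0$. The operator $y\Phi\partial_y$ raises the order in $xy$, so this suffices.

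Integrating along the trajectory gives
\[
V=\Psi(1,e^{-S-V})-\Psi(e^{-T},1)+O(\Lambda^Ce^{-nm}),\qquad\Lambda:=|T|+|\lambda-\lambda_0|^{-1}.
\]
Replace the right side by a Taylor polynomial and substitute the identity into itself $n$ times. We obtain $V_n\in\cH_0[e^{-S},e^{-T},T/t]$, where $t:=S-\lambda_0T$, with $V-V_n=O(\Lambda^Ce^{-nm})$ for a larger $C$. If $1/t\in\cH_0$, it follows that $V\in\cH_j$.

Otherwise $t$ is a nonzero linear function of $z_{k+1},\dots,z_N$, and we take it as a coordinate. The operator $f\mapsto(f-f|_{t=0})/t$ preserves $\cH_j$. By the maximum principle it also preserves the error bounds. Applying it $C$ times to $t^CV-t^CV_n$, for a large integer $C$, shows again that $V\in\cH_j$.
\end{proof}

\section{Weierstrass rings}\label{weier}

Let $\kappa$ be a field of characteristic $0$ and $u=(u_1,\dots,u_s)$. Let $\kappa[[u;x]]$ be the ring of series $\sum c_{\alpha\nu}u^\alpha x^\nu$ with $\alpha\in\mathbb N^s$ and $\nu$ in a natural set. For $s=0$ and $\kappa$ algebraically closed, this is an algebraically closed field, by the Newton--Puiseux theorem.

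Let $f\ne0$. After a $\QQ$-linear substitution in $u$ and multiplication by some $cx^\nu$, we have $f=u_s^d+f_1$, where all terms of $f_1$ have weight at least $d+1$. Here $u_s$ has weight $1$, the other $u_i$ have weight $d+1$, and $x$ has a large weight. Let $\tau$ denote the quotient on division by $u_s^d$, and put $\theta(y):=-\tau(f_1y)$. For every $g$, the series
\begin{equation}\label{division}
q:=\sum_{n\ge0}\theta^n(\tau g)
\end{equation}
satisfies $\deg_{u_s}(g-qf)<d$.

A ring $A$ between $\kappa[u]$ and $\kappa[[u;x]]$ is a \textbf{Weierstrass ring} if each $A_e:=A\cap\kappa[[u_1,\dots,u_e;x]]$ is closed under the $\partial/\partial u_i$, the normalizations above and division \eqref{division}. For $e=0$ this means that $A_0$ is a field. An example is $\CC\{z\}$. The next lemma is R\"uckert's classical argument.

\begin{lemma}\label{ruckert}
A Weierstrass ring $A$ is Noetherian. Let $P$ be a prime of $A$ and $e:=\dim A/P$. Let $\partial_1,\dots,\partial_M$ be derivations of $A_P$, and suppose that $G_1,\dots,G_r\in PA_P$ have a Jacobian $(\partial_lG_i)$ of rank $r$ modulo $P$.
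\begin{enumerate}
\item After a linear substitution, $A/P$ is a finite extension of $A_e$.
\item $r\le s-e$.
\item Suppose that the $A_P$-span of the $\partial_l$ contains the $\partial/\partial u_i$. Let $D_1,D_2,\dots$ span the derivations in it that kill all $G_i$. If $g$ and all its iterated $D$-derivatives lie in $PA_P$, then $g\in(G)A_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\ne0$ normalized, $A/(f)$ is finite over $A_{s-1}$. By induction, $A$ is Noetherian of dimension $s$, and (1) holds. Put $u':=(u_{e+1},\dots,u_s)$. Dividing by the squares of the elements of $P$ used in this induction gives $A=A_e[u']+P^2$.

By Nakayama's lemma, $\mathfrak m:=PA_P$ is therefore generated by $P\cap A_e[u']$. Over the fraction field of $A_e$, this ideal is maximal. In characteristic $0$ it is locally generated by the minimal polynomials of the $s-e$ coordinates of $u'$. Their Jacobian with respect to $u'$ is a unit of $A_P$. The $G_i$ are independent in $\mathfrak m/\mathfrak m^2$, which gives (2).

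For (3), extend $G$ to a minimal system $(G,y)$ of generators of $\mathfrak m$. Its Jacobian has full rank modulo $\mathfrak m$. So there are combinations $D_i'$ of the $D_l$ with $D'_iy_l=\delta_{il}$. Suppose $g\equiv\sum_{|\alpha|=n}c_\alpha y^\alpha$ modulo $(G)$. Then $\alpha!\,c_\alpha\equiv(D')^\alpha g\equiv0$ modulo $\mathfrak m$. Hence $g\in(G)+\mathfrak m^n$ for all $n$, and Krull's intersection theorem applies.
\end{proof}

We also need \textbf{Abhyankar's inequality} \cite{Abh}: if a valuation ring dominates a Noetherian local domain $B$, then the values of the nonzero elements of $B$ span a $\QQ$-vector space of dimension at most $\dim B$.

\section{Shadows and curve selection}\label{shadows}

Let $a$ be $j$-admissible, and let $\mathfrak p$ be $\ff_j$ or $\fs_{j+1}$. For the moment, call a number negligible if it is $j$-flat, respectively $(j+1)$-small. Choose $u_1,\dots,u_s\in\mathfrak p$, with $s$ maximal, such that some $s\times s$ minor $J$ of $\partial u/\partial z$ is not in $\mathfrak p$. The complex manifold $\{u=0,\ J\ne0\}$ is the \textbf{shadow} of $\mathfrak p$.

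Let $w$ consist of the $N-s$ coordinates not used in $J$. By Newton's lemma, $(u,w)$ is a chart on a ball of non-negligible radius about $a$. The \textbf{base point} is the point $b$ of the shadow, negligibly close to $a$, with $w(b)=w(a)$. The derivations $J\partial/\partial u_i$ and $D_l:=J\partial/\partial w_l$ preserve $R_j$. The $D_l$ also preserve $\mathfrak p$, by the maximality of $s$. We may replace $w$ by any functions from $(R_j)_{\mathfrak p}$ that complete $u$ to a system with non-negligible Jacobian.

\begin{thm}\label{main}
Let $a$ be $j$-admissible, and let $M$ be the shadow of $\ff_j$, with base point $b$.
\begin{enumerate}
\item Every $g\in\ff_j$ vanishes on $M$ near $b$.
\item For every large $C$, the point $b$ belongs to the extension of a standard connected component of $M\cap D_j^\circ(C)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof for $j=0$]
Lemma \ref{ruckert}(3) in $\CC\{z\}$ gives $h\notin\ff_0$ with $hg\in(u)$. Since $h(b)\ne0$, (1) follows. So $M$ coincides near $b$ with the zero set of the prime $\ff_0$. This irreducible germ has arbitrarily small representatives that stay connected when a proper analytic subset is removed, which gives (2).
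\end{proof}

The induction step is in Section \ref{curves}. Here we draw consequences from the theorem at a given level.

\begin{nrmk}\label{nonconstant}
Suppose that Theorem \ref{main} holds at level $j$. An element of $(R_j)_{\ff_j}$ that is infinite at $a$ is not constant on the component in (2). By (1), one of its derivatives $\partial/\partial w_l$ is therefore not $j$-flat. Applied to $X_1$, this gives $\dim M\ge1$.
\end{nrmk}

\subsection*{Convergent series}

Suppose that Theorem \ref{main} holds at level $j$; here flat means $j$-flat. The fraction field $\kappa$ of $R_j/\ff_j$ is a field of germs on $M$ at $b$, and its nonzero elements have non-flat values. Let $U$ range over the sets obtained from the components in (2) by removing the zeros of an element of $R_j\setminus\ff_j$. These sets are standard and connected, and they form a filter base.

Let $\cW$ be the ring of series $\sum c_{\alpha\nu}u^\alpha x^\nu$ with natural support such that:
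\begin{itemize}
\item $(c_{\alpha\nu})$ is a standard family of holomorphic functions on one $U$, each of which represents an element of $\kappa$;
\item the internal sum $\sum|c_{\alpha\nu}|\rho^{|\alpha|+\nu}$ is at most $\Lambda$ within distance $\rho$ of $b$, for some $\rho,\Lambda>0$ with $\rho$ and $1/\Lambda$ not flat.
\end{itemize}
Since $U$ is connected, $\cW$ embeds in $\kappa[[u;x]]$. It is a Weierstrass ring. Indeed, give each variable the radius $\rho^{\text{weight}}$, with $\rho$ non-flat but small enough. Then $\theta$ in \eqref{division} has norm at most $1/2$. Moreover, the coefficients of $q$ are polynomials in those of $f$ and $g$ and in the inverse of one of them.

The same holds with additional variables besides $u$, and for the subring $\cW_0$ of series without $x$. Elements of $\cW_0$ are holomorphic functions of $(u,w)$ on balls of non-flat radius about $a$. The ring $\cW_0$ is closed under the $\partial/\partial z_l$, and it contains $R_j$ by Taylor expansion.

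\begin{lemma}\label{coarse}
Suppose that Theorem \ref{main} holds at level $j$.
\begin{enumerate}
\item At most $N-1$ elements of $R_j$ can vanish at $a$ and have independent differentials there.
\item Let $j<k$, and let $W$ be the shadow of $\fs_{j+1}$. Every element of $\fs_{j+1}$ vanishes on $W$ near its base point. Moreover $\dim W\ge\dim M$, with equality only if $\fs_{j+1}=\ff_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{ruckert}(2) to the prime of functions in $\cW_0$ that vanish at $a$. By Remark \ref{nonconstant}, $s\le N-1$.

For (2), let $P\subseteq\cW_0$ be the prime of functions that are $(j+1)$-small at $a$. For $g\in\fs_{j+1}$, Lemma \ref{ruckert}(3) gives $h\notin P$ such that $hg$ lies in the ideal of the equations of $W$. As $h$ does not vanish at the base point of $W$, the first claim follows. Lemma \ref{ruckert}(2) gives $\dim W\ge\dim M+\dim\cW_0/P$. In case $\dim W=\dim M$, the prime $P$ is the maximal ideal $(u)$, so $\fs_{j+1}=\ff_j$.
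\end{proof}

\subsection*{Formal series}

Now let $j\ge1$, suppose that Theorem \ref{main} holds at level $j-1$, and let $a$ be $j$-admissible. Let $W$ be the shadow of $\fs_j$, with chart $(u,w)$ and minor $J_W$. Let $B$ be the quotient of $R_{j-1}[X_j]$ by the ideal generated by $\fs_j$, and let $\kappa_j$ be its fraction field. We identify $\kappa_j$ with its field of values at the base point.

For $\Delta\in B\setminus\{0\}$ divisible by $J_W^2$, let $\cA_\Delta$ be the ring of series in $\kappa_j[[u;x]]$ such that, for some $m$,
\[
\Delta^{m+|\alpha|+\lceil\nu\rceil}c_{\alpha\nu}\in B\quad\text{for all }\alpha,\nu.
\]
The union $\cA$ of the $\cA_\Delta$ is a Weierstrass ring. This is because a coefficient of weight $n$ in \eqref{division} is a sum of products of $O(n+1)$ coefficients of total weight $O(n+1)$.

Let $x$ stand for the restriction of $e^{-X_j}$ to $W$, a function of $w$. Taylor expansion of \eqref{expansion} in $u$ gives a homomorphism $f\mapsto\hat f$ from $R_j$ to every $\cA_\Delta$. It commutes with the $\partial/\partial u_i$ and $\partial/\partial w_l$, and these preserve $\cA_\Delta$.

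Fix $c\in(0,1)$ with $\|u(a)\|\le e^{-2cX_j(a)}$, and let $\epsilon>0$ be small compared with $c$. Call a point $z$ of $\bigcap_CD_j^\circ(C)$ \textbf{good} for $\Delta$ and $\epsilon$ if
\[
\|u(z)\|\le e^{-c\re X_j},\qquad|\Delta(z)|\ge e^{-\epsilon\re X_j},
\]
and all elements of $\fs_j$ vanish on $W$ near the point $\pi(z)$ obtained from $z$ by setting $u=0$. Here $\Delta$ is represented by a multiple of $J_W^2$, so $\pi(z)$ exists by Newton's lemma.

At a good point, consider the numbers of size at most $e^{C\re X_j}$ for some $C$, modulo those smaller than all powers of $e^{-\re X_j}$. They form a field with a real valuation. The terms of a series in $\cA_\Delta$, with coefficients evaluated at $\pi(z)$, tend to $0$ in this field. Summation is thus a homomorphism $\ev_z$ from $\cA_\Delta$ to its completion, and $\ev_z\hat f=f(z)$ by Taylor's formula. By Lemma \ref{coarse}, $a$ is good for all $\Delta$ and $\epsilon$. So $\ev_a$ is defined on $\cA$.

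\begin{df}
The point $a$ is \textbf{$j$-Puiseux} if $\fs_j=\ff_{j-1}$, the shadow $W$ is a curve and, for the choice $w=X_j$, each coordinate of $a$ has an asymptotic expansion $\sum_{\nu\ge0}c_\nu e^{-\nu X_j(a)}$ with natural support and with $c_\nu\in{}^*\CC$ algebraic over $\kappa_j$.
\end{df}

\begin{lemma}\label{puiseux}
If the shadow of $\ff_j$ is a curve, then $a$ is $j$-Puiseux.
\end{lemma}

\begin{proof}
Let $P:=\ker\ev_a$. Lemma \ref{ruckert}(2), applied to the $N-1$ equations of the shadow, gives $\dim W+\dim\cA/P\le1$. By Lemma \ref{coarse} and Remark \ref{nonconstant}, $W$ is a curve, $\fs_j=\ff_{j-1}$, and we may take $w=X_j$. Moreover $P$ is maximal, so each $\ev_au_i$ is algebraic over $\cA_0$. The Newton--Puiseux theorem gives expansions of the $u_i(a)$, and Taylor's formula gives those of the coordinates.
\end{proof}

\subsection*{Curve selection}

Let $\cE$ be the ring generated by $R_{j-1}$, $R_{j-1}^\dagger$, the functions $1/z_1,\dots,1/z_k$ and all $e^{\nu X_j}$. It is closed under derivatives and $\dagger$.

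\begin{prop}\label{selection}
Suppose that Theorem \ref{main} holds at level $j-1$. Let $a$ be $j$-admissible, and let $f_1,\dots,f_m\in\cE$ be real functions that are nonnegative at $a$. There is an internal connected set $S$ of $j$-admissible points, on which all $f_i\ge0$, that contains $a$ and a $j$-Puiseux point.
\end{prop}

\begin{proof}
Let $S$ be the component containing $a$ of the set of $j$-admissible $z$ with $\|z\|=\|a\|$ and all $f_i(z)\ge0$. The sublevel sets of $X_k$ in $S$ are compact. So we can choose $a'\in S$ minimizing $(X_k,z_1,\dots,z_N)$ lexicographically. We show that $a'$ is $j$-Puiseux. All ideals and shadows below refer to $a'$.

\emph{Step 1: a Noetherian ring.} Form $\cW$ at level $j-1$, with an additional variable $v_\iota$ for each $\iota\in I_{j-1}$ with $\lev Z_\iota>j$. Let $r$ be the number of these variables. Substitute $x=e^{-X_j}$ and $v_\iota=E_\iota$, and invert $z_1\cdots z_k$. This gives a Noetherian ring of germs at $a'$, closed under derivatives. By Lemma \ref{conj}, every element of $\cE$ agrees with one of these germs on the manifold defined by the structure equations.

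Choose a longest list $F$ of real elements of $\cE$ that vanish at $a'$, have independent differentials there, and include the structure equations for $I_j$. Let $M'$ be the real manifold $F=0$ near $a'$. If $f\in\cE$ vanishes at $a'$, then so do all its iterated derivatives along $M'$, by maximality. On $M'$, finitely many of these derivatives generate the ideal of all of them. Those satisfy a linear differential system on $M'$ with zero initial value. Hence
\begin{equation}\label{generic}
f\in\cE,\ f(a')=0\quad\Longrightarrow\quad f=0\text{ on }M'\text{ near }a'.
\end{equation}

\emph{Step 2: $\dim M'\le1$.} By \eqref{generic}, the function $\|z\|^2$ is either constant or regular on $M'$. So its level set $M''$ through $a'$ is a manifold of dimension at least $\dim M'-1$. By \eqref{generic} again, $M''$ lies in $S$ near $a'$. Thus $a'$ is a critical point of $X_k$ on $M''$. This is expressed by the vanishing of minors in $\cE$, so $X_k$ is constant on $M''$. The same argument then applies to $z_1,\dots,z_N$ in turn. Hence $M''$ is a point.

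\emph{Step 3: counting dimensions.} Let $P\subseteq P'$ be the primes of elements of $\cW$ whose value at $a'$ is zero, respectively $j$-flat. Let $r_0$ be the $\QQ$-rank of the $r$ forms $\beta_\iota T_\iota-Z_\iota$ modulo forms of level at most $j$. There are $r-r_0$ binomial relations $v^\gamma=\omega v^{\gamma'}$ with independent $\gamma-\gamma'$, where $\omega$ is the exponential of a form of level at most $j$.

The $\partial/\partial z_l$ act on $\cW_P$ by the chain rule and kill these relations modulo $P$. The Jacobian of the relations with respect to $v$ has full rank modulo $P$. Together with $N-1$ equations of $M'$, they give by Lemma \ref{ruckert}(2)
\[
N-1+r-r_0\le s+r-\dim\cW/P,
\]
where $s\le N-1$ is the codimension of the shadow of $\ff_{j-1}$.

The valuation ring of numbers of size at most $e^{CX_j}$ dominates $(\cW/P)_{P'}$, and the values of the $v_\iota$ have rank $r_0$. By Abhyankar's inequality,
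\[
\dim\cW/P'\le\dim\cW/P-r_0\le s-(N-1)\le0.
\]
So the shadow is a curve and $P'$ is maximal. Each $u_i(a')$ therefore has an expansion in powers of $e^{-X_j}$ with coefficients algebraic over $\kappa$. Its exponents are positive, because $u_i(a')$ is $(j-1)$-flat and nonzero coefficients are not. Hence $u_i\in\fs_j$, and so $\fs_j=\ff_{j-1}$. In particular $z_j\notin\ff_{j-1}$. By Remark \ref{nonconstant} we may repeat the argument with $w=X_j$, and Taylor's formula gives the expansions of the coordinates.
\end{proof}

\section{Phragm\'en--Lindel\"of estimates}\label{PL}

A \textbf{gauge} is a continuous, decreasing, integrable function $\delta$ on $[0,\infty)$ with $\delta(\sigma)\ge(1+\sigma)^{-2}$. Let $\eta$ be either $0$ or a decreasing, non-integrable function $[0,\infty)\to(0,\frac1{10}]$ with $|\eta'|\le\eta/4$. An \textbf{$\eta$-domain} is a set
\[
\bigl\{\zeta=e^{\sigma+i\theta}:\ \sigma>R,\ -\tfrac\pi2+\delta(\sigma)<\theta<\tfrac\pi2+\eta(\sigma)-\delta(\sigma)\bigr\},
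\]
where $\delta$ is a gauge and $R$ is large. For $\eta=0$ we call it a \textbf{standard domain}. \textbf{Eventually} means on some standard domain.

A function is \textbf{tempered} if it is eventually $O(e^{C\re\zeta})$ for some $C$. It is \textbf{flat} if it is eventually $O(e^{-n\re\zeta})$ for each $n$. Below, $\Gamma$ is a simple curve going to infinity along which $\arg\zeta\to0$.

\begin{lemma}\label{pl}
There are absolute constants $\epsilon_0,c_0\in(0,1)$ with the following properties. Put $m_\eta(\rho):=\rho\exp(-\epsilon_0\int_0^{\log\rho}\eta)$.
\begin{enumerate}
\item If $f$ is smooth and tempered, $\dbar f$ is flat and $f=0$ on $\Gamma$, then $f$ is flat.
\item Let $f$ be smooth and bounded on an $\eta$-domain, and suppose that $f=O(e^{-nm_\eta(|\zeta|)})$ on $\Gamma$ for all $n$. If $\dbar f=0$, then $f=0$. If $\dbar f=O(e^{-U(|\zeta|)})$, where $U(\rho)\ge\rho$ and $U/m_\eta$ is increasing for large $\rho$, then $f=O(e^{-U(c_0|\zeta|)/2})$ on $\Gamma$.
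\end{enumerate}
\end{lemma}

\begin{proof}
Shrink the domain $\Omega$ so that $f$ is smooth on its closure, and let $\delta$ be its gauge. Put
\[
H(\zeta):=C\int_0^\infty\frac{e^s\zeta}{e^s+\zeta}\,\delta(s)\,ds,\qquad\Theta(\zeta):=\epsilon_0\int_0^\infty\frac{\sqrt{i\zeta}}{\sqrt{i\zeta}+e^{s/2}}\,\eta(s)\,ds.
\]
For $|\arg\zeta|\le2\pi/3$ and $C$ large, we have $H=o(\zeta)$ and
\[
\re H=|\zeta|\delta_1+\epsilon_1\re\zeta,\qquad\delta(\sigma)\le\delta_1=O(\delta(\sigma/2)),\quad0\le\epsilon_1=o(1).
\]
This follows from $\re\frac{e^s\zeta}{e^s+\zeta}=(e^s|\zeta|^2+e^{2s}\re\zeta)/|e^s+\zeta|^2$.

On $\Omega$, the difference $\re\Theta-\epsilon_0\int_0^\sigma\eta$ is bounded by an absolute constant. The imaginary part of the kernel of $\Theta$ is positive and $O(e^{-|s-\sigma|/2})$. So $0\le\im\Theta\le\eta(\sigma)$ if $\epsilon_0$ is small. Hence $\zeta_1:=\zeta e^{-\Theta}$ satisfies $\frac\pi2-\delta(\sigma)\le|\arg\zeta_1|\le\frac{2\pi}3$ on the two unbounded sides of $\Omega$.

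Put $\Xi:=\zeta_1-H(\zeta_1)-C'$ with $C'$ large. Then $\re\Xi\le0$ on $\partial\Omega$. For an absolute constant $A$, we have $\re\Xi\le Am_\eta(|\zeta|)$ on $\Omega$ and $\re\Xi\ge m_\eta(|\zeta|)/A$ far out on $\Gamma$.

Let $f$ be bounded and $\lambda>0$, and suppose that $fe^{\lambda\Xi}$ is bounded on $\Gamma$. We claim that
\begin{equation}\label{basic}
|f|e^{\lambda\re\Xi}\le\sup|f|+C\sup_\Omega\bigl(|\zeta|^2|\dbar f|e^{\lambda\re\Xi}\bigr),
\end{equation}
with $C$ independent of $\lambda$. The Cauchy transform of $e^{\lambda\Xi}\dbar f$ over $\Omega$ is bounded by a constant times the last supremum. Subtract it from $fe^{\lambda\Xi}$. The result is holomorphic, of exponential type, and bounded on $\partial\Omega$ and on $\Gamma$. Each side of $\Gamma$ lies in a sector of opening less than $\pi$, so it is bounded by the Phragm\'en--Lindel\"of principle. The maximum principle gives \eqref{basic}.

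For (1), multiply $f$ by $e^{-C\zeta}$ to make it bounded. Given $\lambda$, choose $\Omega$ so that the right side of \eqref{basic} is finite, and note that $\re\Xi\ge\frac12\re\zeta$ eventually.

In (2), if $\dbar f=0$, let $\lambda\to\infty$. Otherwise fix $\zeta\in\Gamma$ of large modulus $\rho$, and take $\lambda:=U(c_0\rho)/(2Am_\eta(c_0\rho))$. At a point of modulus $\rho'$ we have $\lambda\re\Xi\le\frac12U(\max(\rho',c_0\rho))$. So the right side of \eqref{basic} is $O(e^{U(c_0\rho)/2})$. Since $m_\eta(c_0\rho)\le c_0^{1/2}m_\eta(\rho)$, we have $\lambda\re\Xi(\zeta)\ge U(c_0\rho)$ if $c_0^{-1/2}\ge2A^2$.
\end{proof}

\subsection*{Regular fields}

Consider the ring of tempered continuous germs modulo flat germs. A subfield $\cK\supseteq\CC$ of it is \textbf{regular} if each of its elements has a limit in $\CC\cup\{\infty\}$ along the filter of standard domains. It is \textbf{smooth} if moreover $\zeta\in\cK$ and each element has a smooth representative $f$ such that $\dbar f$ is flat and $f':=\partial f/\partial\zeta$ lies in $\cK$.

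\begin{lemma}\label{algebraic}
An irreducible polynomial over a regular field $\cK$ eventually has distinct continuous roots, and each of them generates a regular field over $\cK$.
\end{lemma}

\begin{proof}
The discriminant has a tempered inverse, and standard domains are simply connected. This gives the roots. Each element $y$ of the extension satisfies a polynomial over $\cK$. After division by a dominant coefficient, this polynomial has a nonzero limit. So the set of cluster values of $y$ is finite. It is also connected.
\end{proof}

In a smooth regular field, a \textbf{scale} is a function $V\to\infty$ with $\arg V=O(\zeta^{-n})$ on the real axis for all $n$. We put $\lambda_V:=\zeta V'/V$. Arguments are continued from the real axis.

\begin{lemma}\label{geometry}
Let $Y$ be a scale with $Y/\zeta\to\infty$. There are $\eta\ne0$ and a smooth map $\chi$ on an $\eta$-domain, with $Y\circ\chi=\mathrm{id}$, that maps $\Gamma:=Y(\text{real axis})$ back to the real axis and has the following properties.
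\begin{enumerate}
\item Each standard domain contains the image under $\chi$ of some $\eta$-domain.
\item Let $V=O(Y)$ be a scale. Then $V\circ\chi$ eventually lies in any given standard domain, and $-\frac1{10}\le\arg(V\circ\chi)\le2$ on the upper half of some $\eta$-domain.
\end{enumerate}
If $\lim\lambda_Y\ge2$, one can take $\eta=\frac1{10}$.
\end{lemma}

\begin{proof}
Elements of $\cK$ satisfy the mean value property, and hence Cauchy's estimates, up to flat errors. As $\log|V|=O(|\zeta|)$, all derivatives of $\log V$ are bounded on the real axis. By interpolation between these bounds and that on $\arg V$, their imaginary parts are $O(\zeta^{-n})$. So $\lambda_Y$ has a limit in $[1,\infty]$, and $p:=\lambda_V/\lambda_Y$ has a limit in $[0,1]$.

Start at a large real $\zeta_0$ with $|Y(\zeta_0)|=e^\sigma$; note that $\sigma=O(\zeta_0)$. Lift the arc $Y=e^{\sigma+i\theta}$, $|\theta|\le2$. As long as the lift stays in a suitable standard domain, $|\zeta|\asymp\zeta_0$ and
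\[
\frac{d\arg V}{d\theta}=\re p+O(\sigma^{-2}).
\]
We claim that one of the following holds, the last two with $\lim p=1$:
\begin{enumerate}
\item[(a)] $\lim p<1$, and $|\arg V|\le c|\theta|+o(1)$ for any fixed $c>\lim p$;
\item[(b)] $Y=O(V)$, and $|\arg V|\le|\theta|+\delta_1(\sigma)$ for a gauge $\delta_1$;
\item[(c)] $|\arg V|\le|\theta|(1-r_0/2)+O(\sigma^{-2})$, where $r_0:=1-\re p(\zeta_0)$ is a positive, decreasing, non-integrable function of $\sigma$ with $r_0'=o(r_0)$.
\end{enumerate}

Case (a) is clear, so let $r:=1-p\to0$. If $\zeta^2r$ has a finite limit, we are in case (b). Otherwise $r$ and $\zeta r'/r$ are real up to $O(\zeta^{-n})$ on the real axis, and $\zeta r'/r$ has a limit in $[-2,0]$. Since $r\to0$, the element $r'/r$ is not $O(\zeta^{-2})$, so $|r_0|$ is ultimately decreasing. Also $d\log r/d\log Y$ has a finite limit $q\le0$, so $|r|\le2|r_0|$ along the arc.

If $r_0$ is integrable, we get (b). If not, then $q=0$, so $\re r/r_0\ge\frac12$ along the arc. In this case $r_0>0$, because $\int r_0\,d\sigma=\log|Y/V|+O(1)$ is bounded below. This is (c).

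Apply the claim to $V=\zeta$, for which (b) is excluded. Take $\eta$ to be a small constant in case (a), and $\eta=r_0/2$ for large $\sigma$ in case (c). When $\lim p=1$ we have $\log|V|\ge\sigma/2$, and $\delta(\sigma/2)$ is a gauge whenever $\delta$ is. So the lifts over a suitable $\eta$-domain never leave a prescribed standard domain. This defines $\chi$ and proves (1). The claim for general $V$ gives (2).
\end{proof}

\section{Continuation of curves and quasianalyticity}\label{curves}

We now assume Theorem \ref{main} at all levels below $j$, and prove it at level $j$.

Let $a$ be $j$-Puiseux. By Lemma \ref{puiseux}, it is $i$-Puiseux for $1\le i\le j$. Let $W_i$ be the shadow of $\fs_i=\ff_{i-1}$, let $b_i$ be its base point for $w=X_i$, and put $\zeta_i:=X_i(a)$. When working in the variable $X_i$, we use the exact determination of $\phi_\iota$ if $\lev Z_\iota\le i$, and the glued one otherwise.

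\begin{prop}\label{tower}
For $1\le i\le j$ there is a smooth map $\gamma_i$ on a standard domain such that:
\begin{enumerate}
\item $\gamma_i$ solves the equations of $W_i$ and $X_i=\zeta$, it satisfies $\gamma_i(\zeta_i)=b_i$, and $\im\gamma_i=O(\zeta^{-n})$ on the real axis for all $n$;
\item $\gamma_i$ eventually lies in each $D_i(C)$, and for exact $\iota$ the function $e^{T_\iota}\circ\gamma_i$ eventually lies in each standard domain;
\item composition with $\gamma_i$ identifies $\kappa_i$ with a smooth regular field, whose elements are eventually $O(e^{\epsilon\re\zeta})$ for every $\epsilon>0$.
\end{enumerate}
\end{prop}

We first derive two lemmas from this statement for a given $i$. Let $y$ be algebraic over $\kappa_i$. By Lemma \ref{algebraic}, we regard it as a function with the given value at $\zeta_i$, and we put $\cK:=\kappa_i(y)$. Let
\[
\hat z=\gamma_i+\sum_{\nu>0}c_\nu e^{-\nu\zeta},\qquad c_\nu\in\cK^N,
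\]
be a finite sum. Let $G\in R_i[\zeta]^r$, and let $J$ be its Jacobian determinant with respect to $r$ of the coordinates.

\begin{lemma}\label{lift}
Suppose that $|J(\hat z)|\ge e^{-A\zeta}$ and $\|G(\hat z)\|\le e^{-n\zeta}$ at $\zeta=\zeta_i$, where $n$ exceeds a bound depending only on $A$ and $G$. Then changing these $r$ coordinates of $\hat z$ by $O(e^{-n\re\zeta/2})$ gives a smooth solution $\gamma$ of $G=0$ on a standard domain. For $f\in R_i$, the function $f\circ\gamma$ has an asymptotic expansion in real powers of $e^{-\zeta}$ with coefficients in $\cK$. In particular, it is flat if its value at $\zeta_i$ is $i$-flat.
\end{lemma}

\begin{proof}
For glued $\iota$, the quotient $e^{T_\iota}/\zeta$ along $\gamma_i$ has a limit and is infinite at $\zeta_i$. So near $\gamma_i$, each element of $R_i$ is locally holomorphic up to a flat error. Taylor expansion of \eqref{expansion} about $\gamma_i$ gives an expansion of $f\circ\hat z$ over $\cK$.

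Nonzero elements of $\cK$ and their inverses are eventually $O(e^{\epsilon\re\zeta})$. So the inequalities at $\zeta_i$ bound the leading exponents, and they hold eventually up to factors $e^{\epsilon\re\zeta}$. Newton's lemma gives $\gamma$. Newton's iteration in the field of formal series over $\cK$ gives finite sums that solve $G=0$ to any order. By the estimate in Newton's lemma, $\gamma$ is asymptotic to them.
\end{proof}

The triple $\mathbf z:=(\gamma_i,y,\gamma)$ solves a square block-triangular system. It consists of $X_i=\zeta$ and the equations of $W_i$ for the first block, the minimal polynomial of $y$, the equations $G=0$, and the formulas for the unchanged coordinates of $\hat z$. In all equations but the first, replace $\zeta$ by $X_i$ of the first block. The system then reads $X_i=\zeta$, $\mathbf G(\mathbf z)=0$, and its Jacobian has a tempered inverse.

Implicit differentiation shows that $\dbar\mathbf z$ is flat. So $y$ and the functions of $R_i$, evaluated on either of the other blocks, generate a smooth regular field. The limits exist because all these functions have expansions over $\cK$. By Proposition \ref{tower}(1), the $e^{T_\iota}\circ\gamma_i$ with $\iota\in I_i$ are scales in this field. We write them simply as $e^{T_\iota}$.

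\begin{lemma}\label{change}
Let $Y$ be a scale with $Y/\zeta\to\infty$, given by a quotient of elements of $R_i$ on one block, and let $\eta,\chi,\Gamma$ be as in Lemma \ref{geometry}. Switch to the exact determination for all $\iota\in I_i$ with $e^{T_\iota}=O(Y)$. Then $\mathbf G=0$ has a solution $\mathbf z_Y$, parametrized by $Y$ on an $\eta$-domain, such that:
\begin{enumerate}
\item $\mathbf z_Y=\mathbf z\circ\chi$ on $\Gamma$, and for each $n$ we have $\mathbf z_Y-\mathbf z\circ\chi=O(e^{-n\re\chi})$ on some $\eta$-domain;
\item $\dbar\mathbf z_Y=O\bigl(\sum\exp(-c|e^{T_\iota}\circ\chi|)\bigr)$, summed over the $\iota\in I_i$ that are still glued.
\end{enumerate}
Estimate (2) also holds for $f\in R_i$ evaluated on a block, and for $Y=\zeta$ with $\eta=0$.
\end{lemma}

\begin{proof}
Let $\iota$ be an index whose determination is switched. Apply Lemma \ref{geometry}(2) to the scales $e^{T_\iota}$ and $e^{T_\iota}-3n\zeta$. On the upper half of a suitable $\eta$-domain, $T_\iota$ lies in the part of $\Sigma$ where the two determinations agree. On the lower half, $e^{T_\iota}$ lies in a standard domain and $\re e^{T_\iota}\ge3n\re\chi$. So there they differ by $O(e^{-n\re\chi})$.

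On the last block, $T_\iota$ differs from its value on the first by $O(e^{-c\re\chi})$. This is much less than the angular margin $(1+\re T_\iota)^{-2}$ of a standard domain, so the same conclusions hold.

Hence $\mathbf z\circ\chi$ solves the new system up to $O(e^{-n\re\chi})$, and exactly on $\Gamma$. Newton's lemma with $\Lambda=e^{C\re\chi}$ gives (1). Implicit differentiation gives (2) with an additional factor $e^{C\re\chi}$. That factor is absorbed, because $e^{T_\iota}/\zeta\to\infty$ for glued $\iota$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
For $i=1$, take the Puiseux parametrization of $W_1$ by $\zeta=1/z_1$ that passes through $b_1$. Its coefficients are real, because $\im b_1$ is $1$-small. The field $\kappa_1$ consists of convergent Puiseux series, and no $\iota$ is exact.

Assume the statement for some $i<j$. Let $u$ be the equations of $W_{i+1}$. By Remark \ref{nonconstant}, the system $(u,X_i-\zeta)$ has a Jacobian that is not $i$-flat at $a$. Apply Lemma \ref{lift} to it, with a long truncation of the expansion of $a$ as $\hat z$. We get a solution $\gamma$ such that $\gamma(\zeta_i)-a$ is $i$-flat. For $f\in R_i$, the function $f\circ\gamma$ is flat exactly when $f\in\ff_i$.

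\emph{The curve $\gamma$ is real up to a flat error.} Choose $C$ such that the uniqueness radius in Newton's lemma at $\gamma(\zeta)$ exceeds $e^{-C\zeta}$. The structure equations for $I_i$ hold at $a$, so they hold along $\gamma$ up to flat errors. By Lemma \ref{conj}, there is $\tilde u\in R_i^{N-1}$ such that $u^\dagger-\tilde u$ is flat at $a$ and along $\gamma$ on the real axis; terms with a factor $E_\iota$, $\lev Z_\iota>i$, are flat and are dropped. Since $a$ is real, $\tilde u$ is flat at $a$, hence along $\gamma$.

So $u(\overline{\gamma(\zeta)})$ is flat for real $\zeta$, and $X_i(\overline{\gamma(\zeta)})=\zeta$. By Newton's lemma, at each infinite real $\zeta$ the distance $\|\bar\gamma-\gamma\|$ is either flat or greater than $e^{-C\zeta}$. It is continuous and flat at $\zeta_i$. Hence it is flat on the real axis.

\emph{Change of variable.} Since $z_{i+1}\notin\ff_i$, the function $Y:=X_{i+1}\circ\gamma$ is now a scale, and $Y/\zeta\to\infty$. Let $\gamma_{i+1}$ be the last block of $\mathbf z_Y$, restricted to a standard domain. The determinations are the right ones, since $e^{T_\iota}=O(Y)$ exactly when $\lev Z_\iota\le i+1$.

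Property (1) follows from Lemma \ref{change}(1), the previous paragraph and the bound $|Y|\le e^{C\re\zeta}$. Property (2) follows from Lemma \ref{geometry}, applied also to the scale $Y-C\zeta$.

For (3), Lemma \ref{change}(2) shows that $\dbar(f\circ\gamma_{i+1})$ is flat in the variable $Y$ for $f\in R_i$. Let $f\in\ff_i$. By Theorem \ref{main} at level $i$, the analytic function $f\circ\gamma$ on the real axis vanishes near $\zeta_i$, hence identically. So $f\circ\gamma_{i+1}$ vanishes on $\Gamma$, and it is flat by Lemma \ref{pl}(1). Quotients of elements outside $\ff_i$ keep their limits, by Lemma \ref{change}(1). They are $O(e^{C\re\chi})$, and $\re\chi=o(\re Y)$. The chain rule gives closure under differentiation.
\end{proof}

\begin{prop}\label{qa}
Let $\gamma$ be as in Lemma \ref{lift}, with $i=j$, and let $g\in R_j$. If $g\circ\gamma$ is flat, then it vanishes on the real axis near $+\infty$.
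\end{prop}

\begin{proof}
Multiplying by $e^{-CX_j}$, we may assume that $g$ is bounded. Fix a large integer $n_0$ that exceeds the finite ones among the limits of $\lambda_V$, for $V=e^{T_\iota}$. Among $\zeta$, $\zeta^{n_0}$ and the $e^{T_\iota}$ with $\iota\in I_j$ glued, choose one scale of each order of magnitude. List them as $\zeta=Y_0\ll Y_1\ll\dots\ll Y_m$.

Evaluating $g$ on the last block of $\mathbf z_{Y_l}$ gives a bounded function $f_l$ on an $\eta_l$-domain in the variable $Y_l$, with $\eta_0=0$. On the image of the real axis it equals $g\circ\gamma$. By Lemma \ref{change}, $\dbar f_l=O(e^{-c|Y_{l+1}|})$ for $l<m$, and $f_m$ is holomorphic. We show by induction on $l$ that, on the real axis,
\begin{equation}\label{step}
g\circ\gamma=O\bigl(\exp(-n\,m_{\eta_l}(|Y_l|))\bigr)\quad\text{for all }n.
\end{equation}
For $l=0$ this is the hypothesis. For $l=m$ it gives the conclusion, by Lemma \ref{pl}(2).

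Assume \eqref{step} for some $l<m$. Let $U(\rho)$ be the value of $|Y_{l+1}|$ at the real point where $|Y_l|=\rho$. The derivative of $\log(Y_{l+1}/Y_l)$ is real up to $O(\zeta^{-n})$ and not integrable. So $U(\rho)/\rho$ is ultimately increasing.

Suppose first that $d\log Y_{l+1}/d\log Y_l$ has a finite limit. Then $|Y_{l+1}|\asymp U(|Y_l|)$ on the domain, and $U(c_0\rho)\asymp U(\rho)$. Lemma \ref{pl}(2) gives $g\circ\gamma=O(e^{-c'|Y_{l+1}|})$. Since $\eta_{l+1}$ is not integrable, $m_{\eta_{l+1}}(\rho)=o(\rho)$, and \eqref{step} follows for $l+1$.

Suppose now that this limit is infinite. Then $\lim\lambda_{Y_l}\ge n_0$, and $Y_{l+1}=e^T$ for a scale $T=O(\zeta)$. As $\lim\lambda_T\le1$, we have $|dT/d\log Y_l|\le2|T|/n_0$. So a bounded change of $\log Y_l$ multiplies $T$ by $1+O(1/n_0)$. Lemma \ref{pl}(2), with the weight $U^{1-O(1/n_0)}$, gives
\[
g\circ\gamma=O\bigl(\exp(-|Y_{l+1}|^{1-O(1/n_0)})\bigr),
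\]
with an absolute constant in the exponent. Here $\eta_{l+1}=\frac1{10}$, so $m_{\eta_{l+1}}(\rho)=\rho^{1-\epsilon_0/10}$. For $n_0$ large, \eqref{step} follows for $l+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} at level $j$]
Let $a$ be any $j$-admissible point. Write $G$ for the equations of $M$, and $J$ and $D_l$ for their minor and tangent derivations. The letters $u,W,\cA,c$ refer to the formal series of Section \ref{shadows}. Let $g\in\ff_j$, possibly $g=0$.

\emph{A formal identity.} All $D^\alpha g$ lie in $\ff_j$. By Lemma \ref{ruckert}(3), there are $\Delta$ and $h\in\cA_\Delta$ with $\ev_ah\ne0$ and $h\hat g\in(\hat G)\cA_\Delta$. Since the $D_l$ kill $G$,
\begin{equation}\label{identity}
h^{|\alpha|+1}\widehat{D^\alpha g}\in(\hat G)\cA_\Delta\quad\text{for all }\alpha.
\end{equation}

Choose $A$ such that $J(a)$ and $\ev_ah$ have valuation less than $A$, where $e^{-X_j}$ has valuation $1$. By matching terms of lowest order successively, we find a polynomial $h_0$ in $1/\Delta$ and the $e^{\nu X_j}$, with coefficients in $R_{j-1}[X_j]$, such that $h-\hat h_0$ has only terms of very high order. If $\epsilon$ is then chosen small, $\ev_z(h-\hat h_0)$ has valuation greater than $A+1$ at every good point $z$.

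\emph{Moving the point.} Let $n$ be large, and let $G_0,J_0$ be partial sums of the expansions \eqref{expansion} of $G,J$ with error $O(e^{-(n+1)X_j})$. At $a$ we have
\[
\|u\|\le e^{-2cX_j},\quad|\Delta|\ge e^{-\epsilon X_j/2},\quad|J_0|,|h_0|\ge e^{-AX_j},\quad\|G_0\|\le e^{-nX_j}.
\]
After squaring and clearing denominators, these are inequalities between real elements of $\cE$. Proposition \ref{selection} gives a connected set $S\ni a$ on which they hold, and a $j$-Puiseux point $a'\in S$.

Let $\Omega$ be the union of the complex balls of radius $e^{-nX_j(z)/3}$ about the points $z\in S$. It is connected, and so is $\pi(\Omega)\subseteq W$. By Lemma \ref{coarse} and the identity theorem, all elements of $\fs_j$ vanish on $W$ near $\pi(\Omega)$. So every point of $\Omega$ is good, and $\ev_zh\ne0$ there. By \eqref{identity}, every $D^\alpha g$ is smaller than all powers of $e^{-\re X_j}$ at each point of $M\cap\Omega$.

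Newton's lemma gives a continuous projection $\pi_M:S\to M\cap\Omega$ with $\pi_M(a)=b$.

\emph{Conclusion.} Apply Lemma \ref{lift} at $a'$, to the system $G$ and a long truncation of the expansion of $a'$. We obtain a curve $\gamma$ in $M$. Its point $\gamma(X_j(a'))$ lies in $\Omega$, on the same local graph of $M$ as $\pi_M(a')$. So every $(D^\alpha g)\circ\gamma$ is flat, and it vanishes on the real axis by Proposition \ref{qa}. The curve is analytic there, and $J\ne0$ along it. Hence $g$ vanishes on $M$ near the points $\gamma(\zeta)$, for $\zeta$ real and large.

The set $\pi_M(S)$, that local graph and a real tail of $\gamma$ together form a connected subset of $M\cap D_j^\circ(C)$. It contains $b$, and it contains standard points. This proves (2), and the identity theorem gives (1).
\end{proof}

\section{O-minimality}\label{omin}

\begin{proof}[Proof of Theorem B]
Suppose that a system has infinitely many regular solutions. Then it has a nonstandard one. Adding an unknown, together with an equation that determines it regularly, preserves regularity. So we may assume that the basic functions are applied to disjoint tuples of unknowns.

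For (B4), add $S$ with $S=\lambda T$, and rewrite the function and its derivatives in terms of $V(T,S,\mu)$. For (B5) with $Z$ infinite, add $T$ with $Z=e^T$. If all unknowns are finite, add the inverse of the squared distance to the standard part of the solution. Then some unknown is infinite.

By Gaussian elimination, there are real affine coordinates $(X_1,\dots,X_k,t)$ such that, at the solution, $1\ll X_1\ll\dots\ll X_k$ and $t$ is infinitesimal. To find them, take an unknown of largest order of magnitude, subtract suitable real multiples of it from the others, and repeat. Put $z_i:=X_{i-1}/X_i$ for $i\le k$, and let the remaining $z_i$ be $t$.

The unknowns become independent forms, and the solution becomes a $k$-admissible point $a$. By Proposition \ref{member}, the equations belong to $R_k$, after modification by multiples of the structure equations. So $N$ elements of $R_k$ vanish at $a$ and have independent differentials there. This contradicts Lemma \ref{coarse}(1).
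\end{proof}

The following combines Lion's theorem \cite{Lion} with \cite[Theorem 1.9]{Wil99}.

\begin{fact}
For each $n$, let $\mathcal F_n$ be an algebra of real analytic functions on $\RR^n$ that contains the affine functions. Suppose that the family is closed under partial derivatives, composition with affine maps, and reciprocals of functions without zeros. Suppose also that every fibre of every map in $(\mathcal F_n)^n$ has finitely many regular points. Then the family generates an o-minimal structure.
\end{fact}

\begin{proof}[Proof of Theorem A]
The functions $s+\sqrt{1+s^2}$ and $s/\sqrt{1+s^2}$ give analytic diffeomorphisms from $\RR^n$ onto the interiors of our boxes. Compose the basic functions with them, and let $\mathcal F$ be the family generated by the results and $\exp$ under the operations in the Fact.

Given a square system from $\mathcal F$, introduce an unknown for each argument, square root and reciprocal occurring in it. Its regular solutions then inject into those of a system covered by Theorem B. So the Fact applies. The basic functions are continuous on their boxes, so $\Rd$ is o-minimal.

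Part (3) holds by the choice of generators, since those of $\Rq$ are continuous on $[0,1]^n$. Part (2) follows from (B4), because changing the transversals or their coordinates only composes the map with restricted analytic functions of $(t,\mu)$.

For (1), we use the desingularization theorem for planar analytic vector fields \cite{IY}. After finitely many blowings-up, a hyperbolic sector is bounded by a finite chain of separatrices joining hyperbolic saddles and saddle-nodes. Its transition map is therefore a finite composition of analytic germs, of the maps described in Section \ref{transition}, and of their inverses. All of these are definable in $\Rd$.
\end{proof}

\section{Return maps of polycycles}\label{poly}

\begin{proof}[Proof of the Corollary]
Choose an analytic transversal to each separatrix of the polycycle. The return map $P_0$ is the composition of the transition maps between consecutive transversals, so it is definable by Theorem A(1). Its set of fixed points is then a finite union of points and intervals. As $P_0$ is analytic for $t>0$, part (1) follows.

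If the vertices are hyperbolic, they persist for small $\mu$, and their separatrices depend analytically on $\mu$. By Theorem A(2), each transition map is definable in $(t,\mu)$ near $0$. Hence so is their composition $P_\mu(t)$, on the definable set where it makes sense. Uniform finiteness and definable triviality \cite[Chapters 3 and 9]{vdD}, applied to the set $\{(t,\mu):P_\mu(t)=t\}$, give part (2).
\end{proof}

\end{document}
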